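# Landau damping and trapping of gravity water waves near monotone shear flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two dimensional gravity water waves of finite depth near a monotone shear flow $U$ with $U''(0)\neq0$. Each short wave running against the current resonates with a critical layer, and this coupling is exponentially weak. Our main results are a.) linear inviscid damping, together with Landau damping of the resonant surface waves, for spectrally stable flows without singular modes; b.) for the same flows, the validity of the linear theory for all nonlinear perturbations of size $\varepsilon$ up to the time $\varepsilon^{-2/3}$, modulo logarithms; c.) for every $U$, stable or not, the convergence of short waves of critical amplitude to the single-wave model of nonlinear critical layers; d.) a polynomial bound for that model. By c.) and d.), the exponent $2/3$ is sharp, and both Landau damping and the short wave instability stop being exponential at a steepness of order $\gamma^{3/2}$, where $\gamma$ is the linear rate divided by the wave frequency.

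## 1. Introduction

Let an ideal fluid of unit density fill the region $-h<y<\eta(t,x)$, with period $2\pi/k$ in $x$. Its velocity $u$ and pressure $p$ satisfy
$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla p+ge_2=0,\qquad \nabla\cdot u=0,\\
&\eta_t=u_2-u_1\eta_x,\quad p=0\ \text{ at } y=\eta,\qquad u_2=0\ \text{ at } y=-h .
\end{aligned}\tag{1.1}
$$
A shear flow $(U(y),0)$ under a flat surface is a steady solution. We assume throughout that
$$
U\in C^\infty([-h,0]),\qquad U'>0\ \text{ on }[-h,0],\qquad U''(0)\ne0, \tag{H}
$$
and we extend $U$ smoothly across $y=0$.

Liu and Zeng [16] analyzed the spectrum of (1.1) linearized at such flows, as a first step towards two further problems. One is inviscid damping, which is delicate because a branch of surface waves runs into the continuous spectrum. The other is the nonlinear dynamics near the shear flow. This paper addresses both.

### 1.1. Scaling and linearization

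We move with the speed $U(0)$ and measure length in units of $1/k$ and time in units of $1/\sqrt{gk}$. Then $g=1$, $x\in\mathbb T=\mathbb R/2\pi\mathbb Z$, the depth is $H=kh$, and the shear flow is $V(y)=\sqrt{k/g}\,(U(y/k)-U(0))$. Let
$$
\nu=V'(0)=\frac{U'(0)}{\sqrt{gk}},\qquad \kappa=\frac{gU''(0)}{U'(0)^3},\qquad \sigma=\operatorname{sgn}\kappa .
$$
Uniformly in $k$,
$$
V'\approx\nu,\qquad V''(0)=\kappa\nu^3,\qquad |V^{(j)}|\lesssim\nu^{2j-1}\ \ (j\ge0),\qquad H\approx\nu^{-2}. \tag{1.2}
$$
We write $f=\langle f\rangle+\operatorname{Re}\sum_{m\ge1}f_me^{imx}$, $\operatorname{curl}u=\partial_yu_1-\partial_xu_2$, $\nabla^\perp=(\partial_y,-\partial_x)$, and $K=u_1|_{y=\eta}$. Solutions of (1.1) are smooth and are normalized by the conserved conditions $\langle\eta\rangle=0$ and $\langle u_1\rangle|_{y=-H}=V(-H)$.

On functions of zero mean in $x$, the linearized system for the velocity $\nabla^\perp\psi$ is
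$$
\begin{aligned}
&\omega_t+V\omega_x=V''\psi_x,\qquad \eta_t=-\psi_x|_{y=0},\qquad K_t=-\eta_x,\\
&\Delta\psi=\omega,\qquad \psi_y|_{y=0}=K-\nu\eta,\qquad \psi|_{y=-H}=0 .
\end{aligned}\tag{1.3}
$$
We measure $(\eta,K,\omega)$ in $\mathcal X=H^{1/4}\times H^{-1/4}\times L^2$. A pair $(m,c)$ is a *mode* if
$$
(V-c)(\phi''-m^2\phi)=V''\phi,\qquad \phi(-H)=0,\qquad c^2\phi'(0)=(1-\nu c)\phi(0)
$$
has a nonzero $H^2$ solution. The mode is *unstable* if $\operatorname{Im}c>0$ and *singular* if $c\in[V(-H),0]$.

We use the following facts from [16, Theorem 1.1 and its proof]. For each $m$ there is exactly one mode with $c>0$. There is $k_->0$ such that exactly one mode with $c<V(-H)$ exists if $mk<k_-$, and none exists otherwise. These modes, which we call *free waves*, are simple roots of the dispersion relation. If $mk=k_-$, then $(m,V(-H))$ is a singular mode.

Our stability assumption is
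$$
U''(0)<0,\quad\text{and no integer } m\ge1 \text{ has an unstable or singular mode.} \tag{S}
$$
By [16, Theorem 1.2], it holds whenever $U''<0$ on $[-h,0]$ and $k_-/k\notin\mathbb N$.

### 1.2. Main results

In non-technical terms, the results are as follows.

- Under (S), the current absorbs every surface wave that has a critical layer, and only the free waves survive.
- This remains true for nonlinear perturbations of size $\varepsilon$ until about the time $\varepsilon^{-2/3}$.
- At that time, short waves can trap the fluid in their critical layers. They then follow one universal system, which depends on $U$ only through the sign of $U''(0)$.

**Theorem 1.1.** *Fix $k$ and assume (H) and (S). There are functions $\phi_m^\pm(y)$ such that every solution of (1.3) in $\mathcal X$ has a decomposition*
$$
\eta_m=\alpha_m^++\alpha_m^-,\qquad \psi_m=\alpha_m^+\phi_m^++\alpha_m^-\phi_m^-+\psi^q_m
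$$
*with the following properties.*

1. *It holds that*
$$
\sup_{t\ge0}\|(\eta,K,\omega)\|_{\mathcal X}^2+\int_0^\infty\Big(\|\partial_x\nabla\psi^q\|_{L^2}^2+\sum_{m>k_-/k}e^{-2\sqrt m/\nu}|\alpha_m^-|^2\Big)dt\le C\|(\eta,K,\omega)(0)\|_{\mathcal X}^2 .
$$
2. *There is a superposition $(\eta^\infty,\psi^\infty)$ of free waves such that*
$$
\|\eta-\eta^\infty\|_{H^{1/4}}+\|\nabla(\psi-\psi^\infty)\|_{L^2}\to0\quad\text{as }t\to\infty,
$$
*uniformly for data in compact subsets of $\mathcal X$.*

The next theorem is nonlinear. It puts no condition on the support of the vorticity or on the form of the surface data.

**Theorem 1.2.** *Fix $k$ and assume (H) and (S). There exist $\varepsilon_0,C>0$ and a compact set $\mathcal K\subset\mathcal X$ with the following property. Suppose*
$$
\|\eta_0\|_{H^6}+\|u_0-(V,0)\|_{H^7}\le\varepsilon\le\varepsilon_0,
$$
*and let $L=|\log\varepsilon|$. Then the solution of (1.1) exists for $0\le t\le\varepsilon^{-2/3}L^{-30}$ and satisfies $\|\eta\|_{H^6}\le C\varepsilon L^{21}$. Moreover, there are a solution $(\eta^\ell,\psi^\ell)$ of (1.3) with data in $\varepsilon\mathcal K$ and a function $\bar V(t,y)$ such that, on this time interval,*
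$$
\|\eta-\eta^\ell\|_{L^2}+\|u-(\bar V,0)-\nabla^\perp\psi^\ell\|_{L^2(y<\min(0,\eta))}\le C\varepsilon^2(1+t)^{3/2}L^{42}. \tag{1.4}
$$

We now drop (S) and let $k\to\infty$. The relevant scales are
$$
\lambda=e^{-\frac1\nu-\frac{1+\kappa}2},\qquad \gamma=\tfrac\pi2|\kappa|\nu^2\lambda^2,\qquad \delta=\frac\gamma\nu,\qquad a=\frac{\gamma^2}{\nu\lambda}=\Big(\frac{\pi|\kappa|}2\Big)^{\frac12}\gamma^{\frac32}. \tag{1.5}
$$
Here $\lambda$ is the attenuation of a wave between the surface and its critical layer, $\gamma$ is the linear rate of growth or damping, $\delta$ is the width of the layer, and $a$ is the critical amplitude. We use the norms
$$
\|f\|_s=\sum_{|j|\le s}\|Z^jf\|_{L^2},\qquad Z=(\partial_x,\delta\partial_y).
$$

The limit system is the *single-wave model* for $A(T)\in\mathbb C$ and a real function $\zeta(T,\theta,Y)$ on $\mathbb T\times\mathbb R$:
$$
\zeta_T+Y\zeta_\theta+F(1+\zeta_Y)=0,\qquad F=\operatorname{Re}(Ae^{i\theta}),\qquad A'=-\frac\sigma\pi\int_{\mathbb R}\zeta_1\,dY . \tag{1.6}
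$$
A solution is a continuous pair with $\zeta\in L^\infty_TH^6$ on bounded time intervals. The last equation means
$$
A(T)-A(0)=-\frac\sigma\pi\lim_{R\to\infty}\int_0^T\!\!\int\frac{R^2\zeta_1}{R^2+Y^2}\,dY\,dT'.
$$
Without the term $F\zeta_Y$, and with $\zeta(0)=0$, one would have $A(T)=e^{\sigma T}A(0)$.

Lemma 2.1 below provides real speeds $c_m^\pm=\pm m^{-1/2}(1+O(\nu))$. Let $\tilde\zeta_k(T,\theta,Y)$ be the value of $(\operatorname{curl}u-V'(y))/(\kappa\nu^2\gamma)$ at the point where
$$
T=\gamma t,\qquad \theta=x-c_1^-t,\qquad V(y)=c_1^-+\gamma Y .
$$

**Theorem 1.3.** *Assume (H). Let $k\to\infty$ and take initial data such that $\tilde u_0=u_0-(V,0)$ satisfies, for a fixed $M_0$,*
$$
\|\eta_0\|_{H^6}+\|\nabla\tilde u_0\|_5+\nu^{-3/2}\|\operatorname{curl}\tilde u_0\|_6\le M_0a . \tag{1.7}
$$
*Suppose that $a^{-1}(\eta_0,K_0-\langle K_0\rangle)\to(\eta^0,K^0)$ and $\tilde\zeta_k(0)\to\zeta^0$ as distributions. Let*
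$$
\alpha_m^{\pm,0}=\tfrac12(\eta_m^0\pm m^{-1/2}K_m^0),\qquad A^0=i\alpha_1^{-,0}.
$$
*Then the following hold.*

1. *System (1.6) has a unique global solution with data $(A^0,\zeta^0)$, and*
$$
|A(T)|+\|\zeta(T)\|_{L^2}\le C\big(|A^0|+\|\zeta^0\|_{L^2}+(1+T)^3\big). \tag{1.8}
$$
*If $\zeta^0=0$ and $|A^0|\ge(1+T)^3$, then also*
$$
\big||A(T)/A^0|^2-1\big|\le C\big((1+T)^3/|A^0|\big)^{1/10}. \tag{1.9}
$$
*The constant $C$ is absolute.*

2. *For each $T_0$ and all large $k$, the solution of (1.1) exists for $0\le t\le T_0/\gamma$. Uniformly on this interval,*
$$
\frac\eta a=\operatorname{Im}\big(A(\gamma t)e^{i(x-c_1^-t)}\big)+\operatorname{Re}\sum_{(m,\pm)\ne(1,-)}\alpha_m^{\pm,0}e^{im(x-c_m^\pm t)}+o(1)\quad\text{in }H^5 .
$$
*Moreover, $\tilde\zeta_k\to\zeta$ locally uniformly.*

The basic example, with $A^0>0$ and $\zeta^0=0$, is the irrotational wave
$$
\eta_0=A^0a\sin x,\qquad \tilde u_0=A^0a\,\nabla\frac{\cos x\,\cosh(y+H)}{\cosh H}. \tag{1.10}
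$$
For $U''(0)>0$, (1.8) shows that the short wave instability of [16] stops growing exponentially at the amplitude $a$. For $U''(0)<0$, (1.9) shows that a wave much larger than $a$ escapes damping for many linear damping times. The latter fact gives the sharpness of Theorem 1.2.

**Corollary 1.4.** *In the setting of Theorem 1.2, there are data with $\varepsilon\to0$ whose solutions exist up to a time $t\le\varepsilon^{-2/3}L^{C}$ at which $\|\eta-\eta^\ell\|_{L^2}\ge\varepsilon L^{-C}$.*

**Remark 1.5.** a.) The case $U'<0$ follows by reflection in $x$.

b.) Theorem 1.1 gives damping in the square integrable sense, with no loss of derivatives. We do not prove pointwise decay rates.

c.) Theorem 1.3 concerns perturbations with the period of the short wave, on bounded intervals of the slow time $T$. Computations suggest that $A$ remains bounded as $T\to\infty$ when $\sigma=1$, see [4]. We prove only (1.8).

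### 1.3. Backgrounds and discussions

• *Spectra.* The linear instability of shear flows under a free surface was studied in [26, 11, 16]. For its description as a resonance with a critical layer, and for asymptotic growth rates, see [22, 27, 6]. The rate $\gamma$ agrees with the short wave asymptotics in [16].

• *Inviscid damping.* In a fixed channel, linear damping is proved in [28, 24, 25]. For nonlinear damping without a free surface, see [5, 13, 18, 10]. Liu and Zeng [15] proved linear damping for capillary gravity waves, in which case short waves are too fast to have critical layers. For pure gravity waves, infinitely many critical layers accumulate at the surface.

• *Lifespan.* Long time existence is known when the vorticity is exactly constant [12]. Near a curved shear flow, the standard energy estimate only gives a lifespan of order $|\log\varepsilon|$.

• *Nonlinear critical layers.* The arrest of Landau damping by trapping was predicted by O'Neil [19], and the single-wave model goes back to [20]. It has been derived by asymptotic expansions for plasmas [7], for wind waves [21, 1], and as a general normal form [4]. A version with finite total mass was obtained from particle dynamics in [9]. We know of no published convergence proof starting from the Euler equations. The usual trapping amplitude is $\gamma^2$. Here it is attained in the critical layer, where the wave is weaker than at the surface by a factor of about $\gamma^{1/2}$.

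• *The method.* The vertical velocity near the surface is therefore far too large for a direct estimate of the vorticity over times $1/\gamma$. We flatten the domain by a map that reproduces the displacement field of all the linear waves, except near their critical layers. This is in the spirit of Lagrangian mean coordinates [3]. The remaining vertical velocity consists of an exponentially small leakage from the waves, a part controlled by inviscid damping, and a quadratic error which loses no derivative.

We also use several known tools: smoothing estimates in the sense of Kato [14], the compactness proof of limiting absorption in [25], an arctangent multiplier as in [28], velocity averaging with a derivative in the source [8], and Alinhac's good unknown [2] in the form used in [17].

**Notations.** We write $X\lesssim Y$ for $X\le CY$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. An unlabelled norm is the $L^2$ norm. From now on $z\in[-H,0]$ denotes the vertical variable in the flat strip.

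## 2. Preliminary analysis

### 2.1. Wave profiles

A *profile* of wave number $m$ is a real triple $(c,\phi,\xi)$, with $c\neq 0$ and $\phi,\xi$ smooth, such that
$$
\phi''-m^2\phi=-V''\xi,\quad \phi(-H)=\xi(-H)=0,\quad \xi(0)=1,\quad \phi(0)=c,\quad \phi'(0)+\nu=1/c. \tag{2.1}
$$
Its *defect* $d=\phi-(c-V)\xi$ vanishes at both ends. If $d=0$, then $(m,c)$ is a mode and $\xi$ is its vertical displacement.

Fix $\vartheta\in C_c^\infty((-1,1))$ such that $\vartheta(0)=1$ and $e^{2s}\vartheta(s)$ is even.

**Lemma 2.1.** *There is $k_*>k_-$ such that for $mk\ge k_*$ there are profiles $(c_m^\pm,\phi_m^\pm,\xi_m^\pm)$ with*
$$
d_m^+=0,\qquad d_m^-=\vartheta(m(z-z_m))\phi_m^-,\qquad V(z_m)=c_m^- .
$$
*With $\nu_m=\nu/\sqrt m$, they satisfy, as $mk\to\infty$ and for each $j\ge0$,*
$$
\sqrt m\,c_m^\pm=\pm1-\tfrac12\nu_m+o(\nu_m),\qquad mz_m=-\nu_m^{-1}-\tfrac12(1+\kappa)+o(1), \tag{2.2}
$$
$$
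\partial_z^j\phi_m^\pm=c_m^\pm m^je^{mz}(1+O(\nu_m))\quad\text{on }[-H/2,0], \tag{2.3}
$$
$$
|\partial_z^j(\xi_m^\pm-e^{mz})|\lesssim\nu_mm^je^{mz/2}\quad\text{on }[-H,0]. \tag{2.4}
$$

*Proof.* Replacing $k$ by $mk$ multiplies $z$ by $m$ and multiplies $V,c,\phi$ by $\sqrt m$. So we may assume that $m=1$ and that $\nu$ is small.

For $\frac12\le|c|\le2$, let $\chi=1$ if $c>0$ and $\chi=1-\vartheta(z-V^{-1}(c))$ if $c<0$. Then $\chi/(c-V)$ is smooth, and it is $O(\nu^{-1})$ with all its derivatives. By (1.2), the potential $Q=V''\chi/(c-V)$ satisfies $|\partial_z^jQ|\lesssim\nu^2$ and $\|Q\|_{L^1}\lesssim\nu^2|\log\nu|$. Solve $f''=(1-Q)f$ with $f(-H)=0$ and $f'(-H)=2e^{-H}$. Variation of parameters and Gronwall's inequality give
$$
|f-e^z+e^{-z-2H}|+|f'-e^z-e^{-z-2H}|\lesssim\nu^2|\log\nu|\,e^z .
$$
Set $\phi=cf/f(0)$ and $\xi=\chi\phi/(c-V)$. Then (2.1) reduces to $c^2f'(0)/f(0)+\nu c=1$. By the intermediate value theorem, this equation has roots $c=\pm1-\nu/2+O(\nu^2|\log\nu|)$.

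The expansion $V=\nu z+\frac12\kappa\nu^3z^2+O(\nu^5|z|^3)$ gives $z_1$, and the equation for $f$ gives (2.3). For $z\ge-1/(2\nu)$ we have $\xi=(\phi/c)(1-V/c)^{-1}$, with $|V/c|\le\frac23$ and $|V/c|\lesssim\nu|z|$. For smaller $z$ we have $|\partial_z^j\xi|\lesssim\nu^{-1}e^z\lesssim\nu e^{z/2}$. This proves (2.4). $\square$

When $k$ is fixed, finitely many $m$ remain. For these we take the $+$ profile to be the free wave with $c>0$. If $mk<k_-$, the $-$ profile is the other free wave. Otherwise we take $\xi=1+z/H$. Then (2.1) becomes $cm\coth(mH)+\mathrm{const}=1/c$, and we take the negative root. Estimate (2.4) holds trivially for these $m$. Under (S), $d_m^-\ne0$ exactly when $mk>k_-$.

### 2.2. The linearized system in terms of wave amplitudes

We often omit the index $m$. Define
$$
b^\pm=\frac{c^\pm}{c^\pm-c^\mp},\qquad \alpha^\pm=b^\pm(\eta_m-c^\mp K_m),\qquad \Xi(\eta,K)=\operatorname{Re}\sum_{m,\pm}\alpha_m^\pm\xi_m^\pm(z)e^{imx}.
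$$
Then $\eta_m=\sum_\pm\alpha^\pm$ and $K_m=\sum_\pm\alpha^\pm/c^\pm$. Let $\xi=\Xi(\eta,K)$ and $q=\omega+V''\xi$. By (2.1),
$$
\psi_m=\sum_\pm\alpha^\pm\phi^\pm+\psi_m^q,\qquad \Delta\psi^q=q,\quad \psi^q_z|_{z=0}=\psi^q|_{z=-H}=0 .
$$
Substitution turns (1.3) into
$$
(\partial_t+imc^\pm)\alpha^\pm=-imb^\pm\psi_m^q(0),\qquad(\partial_t+imV)q_m=imV''w_m, \tag{2.5}
$$
where
$$
w_m=\alpha^-d^-+\psi_m^q-\psi_m^q(0)\sum_\pm b^\pm\xi^\pm .
$$
The function $w$ vanishes at both ends, and
$$
W^\flat:=-w_x=-\psi_x-V\xi_x+\Xi(\psi_x|_{z=0},\eta_x). \tag{2.6}
$$

For the $m$-th Fourier coefficient we use the Hilbert norms
$$
\|f\|_*^2=m\|f\|^2+m^{-1}\|f'\|^2,\qquad \|q\|_\sharp=\sup_{\|f\|_*\le1}\Big|\int_{-H}^0qf\,dz\Big| .
$$
We have $\|f\|_{L^\infty}\lesssim\|f\|_*$, $\|\xi^\pm\|_*\lesssim1$ and $\|q\|_\sharp\le m^{-1/2}\|q\|$. Testing the equation for $\psi^q_m$ with its conjugate gives
$$
\|\psi_m^q\|_*+\|w_m-\alpha^-d^-\|_*\lesssim m^{-1}\|q_m\|_\sharp . \tag{2.7}
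$$
Let $\rho_m=\|d_m^-\|_*$. For $mk\ge k_*$, Lemma 2.1 and the formula $\xi^\pm=(\phi^\pm-d^\pm)/(c^\pm-V)$ give
$$
\rho_m\approx|d^-(z_m)|\approx\frac{e^{-\sqrt m/\nu}}{\sqrt m},\qquad \Big|\int V''\xi^-d^-\Big|\lesssim\nu^2\rho_m^2,\qquad\Big|\int V''\xi^+d^-\Big|\lesssim\nu^2\nu_m\rho_m^2. \tag{2.8}
$$

For such $m$, after enlarging $k_*$, we can remove the term $\psi^q_m(0)$ from the amplitude equations. Set
$$
n^\pm=\frac{b^\pm}{(\phi^\pm)'(0)+\int V''\xi^\pm(b^+\xi^++b^-\xi^-)}=\pm\frac{1+O(\nu_m)}{2\sqrt m},\qquad \beta^\pm=\alpha^\pm-n^\pm\int\xi^\pm q_m .
$$
By (2.5),
$$
(\partial_t+imc^\pm)\int\xi^\pm q_m=im\int(\phi^\pm-d^\pm)q_m+im\int V''\xi^\pm w_m .
$$
Green's formula gives $\int V''\xi^\pm\psi_m^q=-(\phi^\pm)'(0)\psi_m^q(0)-\int\phi^\pm q_m$. Therefore
$$
(\partial_t+imc^\pm)\beta^\pm=imn^\pm\Big(\int d^\pm q_m-\alpha^-\int V''\xi^\pm d^-\Big). \tag{2.9}
$$

### 2.3. The single-wave model

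For $R\ge1$, let $e_R=R/(R^2+Y^2)$ and $o_R=Y/(R^2+Y^2)$. Define
$$
E=\int e_R\zeta_1\,dY,\qquad O=-i\int o_R\zeta_1\,dY,\qquad X=O-\pi\sigma A,
$$
$$
N_E=\int e_R'(F\zeta)_1\,dY,\qquad N_O=-i\int o_R'(F\zeta)_1\,dY .
$$
The first harmonic satisfies $\partial_T\zeta_1+iY\zeta_1=-A-\partial_Y(F\zeta)_1$. Test this with $e_R$ and with $o_R-o_{R'}$, and let $R'\to\infty$. We obtain
$$
E'=RO-\pi A+N_E,\qquad X'=RE+N_O . \tag{2.10}
$$
Conversely, if the second identity holds for all $R$, then letting $R\to\infty$ gives the amplitude equation in (1.6).

**Proposition 2.2.** *A solution of (1.6) is determined by its initial data. It satisfies (1.8) and (1.9) on its interval of existence.*

*Proof.* Insert $A=\sigma(O-X)/\pi$ into $R\operatorname{Re}(\bar AE)$ and use (2.10). This gives
$$
(R-\sigma)\operatorname{Re}(\bar AE)=\frac\sigma{2\pi}\big(|E|^2-|X|^2\big)'+\frac\sigma\pi\operatorname{Re}(\bar XN_O-\bar EN_E). \tag{2.11}
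$$
With $M=\sup_{[0,T]}(|A|+\|\zeta\|)$, we have $|E|+|O|\lesssim R^{-1/2}M$ and $|N_E|+|N_O|\lesssim R^{-3/2}M^2$.

• *Conservation and uniqueness.* The transport equation gives
$$
\frac d{dT}\iint Re_R\,\zeta^2=\iint Re_R'\,F\zeta^2-2\pi R\operatorname{Re}(\bar AE).
$$
Integrate in $T$, use (2.11), and let $R\to\infty$. It follows that
$$
\|\zeta\|^2-\sigma\pi^2|A|^2\ \text{ is constant.} \tag{2.12}
$$
Let $(\dot A,\dot\zeta)$ be the difference of two solutions with the same data, and let $\zeta^{(2)}$ be the second solution. Identities (2.10) and (2.11) also hold for differences. The same argument therefore gives
$$
\|\dot\zeta\|^2-\sigma\pi^2|\dot A|^2=-2\int_0^T\!\!\iint\dot\zeta\,\dot F\,\zeta^{(2)}_Y .
$$
For one large fixed $R$, (2.10) gives $\pi|\dot A|\le\frac12\|\dot\zeta\|+C\int_0^T(|\dot A|+\|\dot\zeta\|)$. Gronwall's inequality proves uniqueness.

• *An almost conserved quantity.* Let $R_j=jR$ for $j=1,2,3$. Choose coefficients $\mu_j$, bounded uniformly in $R\ge1$, with
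$$
\sum\mu_j=1,\qquad\sum j\mu_j=\sigma/R,\qquad\sum j^{-2}\mu_j=0 .
$$
Set $\Theta=\sum\mu_j(R_j-\sigma)\arctan(Y/R_j)$ and $\ell=\sum\mu_jo_{R_j}'$. Then $\Theta$ vanishes at $\pm\infty$, while $\ell$ is even and $\ell(0)=0$. By scaling,
$$
\|\Theta\|\lesssim R^{3/2},\quad\|\ell\|\lesssim R^{-3/2},\quad\|\ell/Y\|\lesssim R^{-5/2},\quad\|(\ell/Y)'\|\lesssim R^{-7/2}.
$$
We have
$$
\Big(\iint\Theta\zeta\Big)'=\iint\Theta'F\zeta=\pi\sum\mu_j(R_j-\sigma)\operatorname{Re}(\bar AE_j),\qquad \pi\operatorname{Re}(\bar AN_O)=\iint o_R'\zeta FF_\theta .
$$
Hence (2.11) gives
$$
\Big(\iint\Theta\zeta-\frac\sigma2\sum\mu_j(|E_j|^2-|X_j|^2)\Big)'=-\iint\ell\zeta FF_\theta+O(R^{-2}M^3).
$$
The cubic term can be removed because $\ell(0)=0$. Let $S=\operatorname{Re}(X_1^2e^{2i\theta})/(4\pi^2)$. Then $|FF_\theta-S_\theta|\lesssim R^{-1/2}M^2$, and (2.10) gives $|S_T|\lesssim R^{1/2}M^2+R^{-3/2}M^3$. Since $\int SF\,d\theta=0$,
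$$
\Big(\iint\frac\ell YS\zeta\Big)'=\iint\Big(\ell S_\theta+\Big(\frac\ell Y\Big)'SF+\frac\ell YS_T\Big)\zeta=\iint\ell\zeta FF_\theta+O(R^{-2}M^3+R^{-7/2}M^4).
$$
Add the last two identities and integrate. Since $\sum\mu_j|X_j|^2=\pi^2|A|^2+O(R^{-1/2}M^2)$, we obtain
$$
\big||A(T)|^2-|A^0|^2\big|\lesssim R^{3/2}M+R^{-1/2}M^2+R^{-5/2}M^3+T(R^{-2}M^3+R^{-7/2}M^4).
$$
If $M\ge(1+T)^3$, the choice $R=(1+T)^{1/5}M^{3/5}$ yields
$$
\big||A(T)|^2-|A^0|^2\big|\lesssim(1+T)^{3/10}M^{19/10}.
$$
This bound is trivial if $M\le(1+T)^3$. Applied at all earlier times and combined with (2.12), it proves (1.8). Under the assumptions of (1.9), estimate (1.8) gives $M\lesssim|A^0|$, and (1.9) follows. $\square$

## 3. Damping and trapping of the gravity water waves

### 3.1. Linear damping

In this subsection $k$ is fixed, (S) holds, and all constants are independent of $m$.

Let $f=(\alpha^-,q_m)$ if $mk>k_-$, and let $f=q_m$ otherwise. In the second case, terms containing $\alpha^-$ are to be omitted below. By (2.5), $f$ solves a closed equation $f_t=-im\mathcal Lf$. The operator $\mathcal L$ is bounded, and it is a compact perturbation of multiplication by $V$. The amplitudes left out of $f$ are exactly those of the free waves.

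**Lemma 3.1.** *Let $\operatorname{Im}c>0$ and $(\mathcal L-c)(\alpha,q)=(\alpha_0,q_0)$. Set $r(c)=\|q_0/(V-c)\|_\sharp$. For large $m$,*
$$
\rho_m|\alpha|+\|q\|_\sharp\lesssim\frac{\rho_m(|\alpha_0|+m^{-1/2}\|q_0\|_\sharp)}{|c-c^-|+m^{-1/2}\rho_m^2}+r(c). \tag{3.1}
$$
*For each fixed $m$ and bounded $c$, we have $|\alpha|+\|q\|_\sharp\lesssim|\alpha_0|+r(c)$.*

*Proof.* The equations are
$$
(V-c)q=V''w+q_0,\qquad(c^--c)\alpha+b^-\psi^q(0)=\alpha_0 .
$$
For $G\in H^1(\mathbb R)$ we have $|\int G(v)(v-c)^{-1}dv|\lesssim\|\hat G\|_{L^1}\lesssim(\|G\|\|G'\|)^{1/2}$. Use $V$ as the variable and extend by zero. It follows that
$$
\|w/(V-c)\|_\sharp\lesssim\|w\|_*\quad\text{whenever } w \text{ vanishes at both ends.} \tag{3.2}
$$

• *Large $m$.* Write $d=d^-$ and $\rho=\rho_m$. By (2.7) and (3.2),
$$
\|q\|_\sharp\lesssim\rho|\alpha|+r,\qquad\|q-\alpha V''d/(V-c)\|_\sharp\lesssim\rho|\alpha|/m+r .
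$$
The resolvent form of (2.9) is
$$
(c^--c)\beta=\beta_0+n^-\Big(\int dq-\alpha\int V''\xi^-d\Big),
$$
and $|\beta-\alpha|\lesssim m^{-1/2}\|q\|_\sharp$. Hence
$$
|\Gamma(c)\alpha-\beta_0|\lesssim m^{-1/2}\big(|c-c^-|(\rho|\alpha|+r)+\rho^2|\alpha|/m+\rho r\big),
$$
where
$$
\Gamma(c)=c^--c-n^-\int\frac{V''d^2}{V-c}+n^-\int V''\xi^-d .
$$
The last two terms of $\Gamma$ are $O(m^{-1/2}\rho^2)$, and the last one is real. Since $U''(0)<0$, we have $n^-V''>0$ on the support of $d$. If $|c-c^-|\lesssim m^{-1/2}\rho^2$, the Poisson integral of $d^2$ and (2.8) therefore give $-\operatorname{Im}\Gamma\gtrsim m^{-1/2}\rho^2$. Consequently
$$
|\Gamma(c)|\gtrsim|c-c^-|+m^{-1/2}\rho^2
$$
for all $\operatorname{Im}c>0$. The error terms containing $\alpha$ can now be absorbed, which proves (3.1).

• *Fixed $m$.* Suppose the estimate fails. Then there are solutions with $|\alpha_j|+\|q_j\|_\sharp=1$ and $c_j\to c$, for which the right side tends to zero. By (2.7), $w_j$ is bounded in $H_0^1$. Thus $V''w_j/(V-c_j)$ is bounded in the dual of $C^{1/4}$, and it is precompact for $\|\cdot\|_\sharp$. A subsequence converges to a nonzero solution of
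$$
q=\frac{V''w}{V-c-i0},\qquad(c^--c)\alpha+b^-\psi^q(0)=0 .
$$

Suppose first that $c$ is the speed of a free wave. Then it is an eigenvalue of two diagonal blocks of the triangular system (2.5), so it has algebraic multiplicity at least two. This is impossible. Indeed, its eigenspace is one dimensional, and variation of parameters shows that the resolvent has a simple pole at a simple root of the dispersion relation.

Otherwise, define the omitted amplitudes by $(c^\pm-c)\alpha^\pm+b^\pm\psi^q(0)=0$. Then $\psi=w+(c-V)\xi$, and
$$
\psi''-m^2\psi=\frac{V''\psi}{V-c-i0},\qquad\psi(0)=c\eta,\quad\psi'(0)=K-\nu\eta,\quad\eta=cK .
$$
If $c=V(z_c)$ with $z_c$ interior, test with $\bar\psi$ and take the imaginary part. This gives $V''(z_c)\psi(z_c)=0$. If $z_c$ is an endpoint, then $\psi(z_c)=0$ already. By Hardy's inequality, $\psi\in H^2$ in every case. Assumption (S) now forces $\psi=0$. Then $\eta=K=0$ and $q=0$, a contradiction. $\square$

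• *Proof of Theorem 1.1.* Let $X_m=m^{1/4}(|\alpha^+|+|\alpha^-|)+\|q_m\|$, so that $\sum X_m^2\approx\|(\eta,K,\omega)\|_{\mathcal X}^2$. By Lemma 3.1, $\mathcal L$ has no spectrum in the upper half plane. There,
$$
(\mathcal L-c)^{-1}f(0)=im\int_0^\infty e^{imct}f\,dt .
$$
Taking the Fourier transform in the variable $V$, we find
$$
\|e^{-imVt}q_0\|_\sharp^2\lesssim\int\frac m{m^2+\tau^2}|\hat q_0(\tau+mt)|^2d\tau .
$$
By Plancherel's theorem, $\int r(c)^2\,d\operatorname{Re}c\lesssim\|q_0\|^2$. Now integrate the square of the bound in Lemma 3.1 over $\operatorname{Re}c$. For bounded $m$ and large $|c|$, use instead $\|(\mathcal L-c)^{-1}\|\lesssim|c|^{-1}$. Letting $\operatorname{Im}c\to0$ gives
$$
m\int_0^\infty\big(\rho_m^2|\alpha^-|^2+\|q_m\|_\sharp^2+\|w_m\|_*^2\big)dt\lesssim X_m(0)^2 . \tag{3.3}
$$
With (2.7) and (2.8), this is the integral estimate of the theorem.

Next, $\frac d{dt}\|q_m\|^2\lesssim m\|w_m\|_*\|q_m\|_\sharp$. For large $m$, (2.9) gives
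$$
\sqrt m\,\frac d{dt}|\beta^-|^2\lesssim m(\rho_m|\alpha^-|+\|q_m\|_\sharp)^2 .
$$
For bounded $m>k_-/k$ we use (2.5) instead. By (3.3), the part of $X_m(t)$ that comes from $f$ is $O(X_m(0))$. The quantity $\|q_m\|_\sharp$, and also $|\alpha^-|$ when $mk>k_-$, is square integrable and Lipschitz in $t$. Hence it tends to zero.

Finally, let $(\tilde\alpha,\tilde q)=(\mathcal L-c^+)^{-1}f$ and $l(f)=b^+\psi^{\tilde q}(0)$. By (2.5), $e^{imc^+t}(\alpha^+-l(f))$ is constant. Letting $c\to c^+$ in Lemma 3.1 and using (2.7), we get
$$
|l(f)|\lesssim m^{-1}\big(|\alpha^-|+\sqrt m\,\|q_m\|_\sharp\big). \tag{3.4}
$$
The second free wave, when present, is treated in the same way. Thus $X_m(t)\lesssim X_m(0)$, and statement 2 holds for each $m$. Dominated convergence gives it for the sum. The uniformity on compact sets follows from linearity and the uniform bound. $\square$

### 3.2. Coordinates that follow the waves

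We treat two regimes together. In both, $\delta=\gamma/\nu$ and $a=(\pi|\kappa|/2)^{1/2}\gamma^{3/2}$.

- **(I)** $k$ is fixed, $\gamma\to0$ is a free parameter, and $M=1$.
- **(II)** $k\to\infty$, $\gamma$ is given by (1.5), and $M$ is any fixed number.

The constants in $\lesssim$ do not depend on $\gamma$ or $M$, and in (II) they do not depend on $k$. We write $\mathcal O(X)$ for a quantity bounded by $C_M\nu^{-C}X$, and $o(1)$ for one that tends to zero with $\gamma$ at fixed $M$. In both regimes $\nu^{1/2}M\lesssim1$ for small $\gamma$, and $\mathcal O(\gamma^s)=o(1)$ for each $s>0$.

Given a solution of (1.1), let $\xi=\Xi(\eta,K)$ and use the coordinates $y=z+\xi(t,x,z)$. Write
$$
J=1+\xi_z,\qquad u=(V(z),0)+v,\qquad\operatorname{curl}u=V'(z)+q .
$$
The Eulerian derivatives become $\partial_i^\xi=\partial_i-(\partial_i\xi/J)\partial_z$ for $i=t,x,z$. The material derivative is $\partial_t+u_1\partial_x+W\partial_z$, where
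$$
JW=v_2-\xi_t-u_1\xi_x,\qquad W|_{z=-H,0}=0 . \tag{3.5}
$$
The divergence, curl and vorticity equations read
$$
\partial_zv_2-\xi_x\partial_zv_1=V'\xi_x-J\partial_xv_1,\qquad\partial_zv_1+\xi_x\partial_zv_2=V'\xi_z+J\partial_xv_2+Jq, \tag{3.6}
$$
$$
q_t+u_1q_x+Wq_z=-V''W. \tag{3.7}
$$
With the Taylor coefficient $\mathfrak a=-p_y|_{y=\eta}$, the surface variables satisfy
$$
\eta_t+K\eta_x=v_2|_{z=0},\qquad K_t+KK_x=-\mathfrak a\eta_x . \tag{3.8}
$$

We also use the critical layer variables
$$
T=\gamma t,\qquad\theta=x-c_1^-t,\qquad Y=\frac{V(z)-c_1^-}\gamma,\qquad\zeta=\frac q{\kappa\nu^2\gamma}.
$$
Sobolev norms of $\zeta$ are taken in $(\theta,Y)$, and $\|f\|_s\approx\delta^{1/2}\|f\|_{H^s_{\theta,Y}}$. In particular, $\|q\|_6\approx\nu^{3/2}a\|\zeta\|_{H^6}$. Define
$$
[f,g]_s=\|f\|_{\dot H^s}+\|g\|_{\dot H^{s-1/2}},\qquad N=a^{-1}\big([\eta,K]_6+\|\partial_x^6v\|\big)+\|\zeta\|_{H^6}.
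$$
All a priori estimates below are made on a time interval where $N\le M$, with $\gamma$ sufficiently small.

Let $|f|_s=\sum_{|j|\le s}\sup_z\|Z^jf\|_{L^2_x}$. For $s\ge2$, the one dimensional Sobolev inequality gives
$$
\begin{gathered}
|f|_s\lesssim\|f\|_s+\|f_z\|_s,\qquad|f|_{s-1}\lesssim\delta^{-1/2}\|f\|_s,\qquad|fg|_s\lesssim|f|_s|g|_s,\\
\|fg\|_s\lesssim|f|_s\|g\|_s,\qquad\|fg\|_s\lesssim|f|_{s-1}\|g\|_s+\|f\|_s|g|_{s-1}.
\end{gathered}\tag{3.9}
$$
Let $\Pi f=\operatorname{Re}\sum_{m\ge1}f_me^{mz+imx}$. By (2.4), the function $\Xi=\Xi(f,g)$ satisfies
$$
\begin{gathered}
\|\Xi\|_{H^j}\lesssim[f,g]_{j-1/2},\qquad\|\Xi-\Pi f\|_{H^j}\lesssim[f,g]_{j-1},\\
|\nabla^j\Xi|_0+|z\nabla^{j+1}\Xi|_0+\big\|(|z|^{1/2}+|z|)\nabla^{j+1}\Xi\big\|\lesssim[f,g]_j .
\end{gathered}\tag{3.10}
$$
In particular $|\nabla\xi|_5\lesssim aN$, so the coordinates are well defined, and $|\xi|_6=o(\delta)$.

**Lemma 3.2.** *We have*
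$$
\|\nabla v\|_5\lesssim\|\partial_x^6v\|+\nu[\eta,K]_{11/2}+\|q\|_5\lesssim aN. \tag{3.11}
$$
*With $P=p+y$, each of the following quantities is $\mathcal O(aN)$:*
$$
\|v\|_6,\quad|v|_5,\quad\|\nabla P\|_{L^2_zH^5_x},\quad\|\mathfrak a-1\|_{H^{9/2}},\quad[\eta_t,K_t]_5,\quad\|W\|_5,\quad|W|_5,\quad\|W_z\|_4,\quad\|\mathfrak a_t\|_{L^\infty}.
$$

*Proof.* Solve (3.6) for $v_z$, and use $\|v_x\|_5\lesssim\|\partial_x^6v\|+\delta\|v_z\|_5$. This gives (3.11). Since $\langle v\rangle=0$ at the bottom, the bounds on $v$ follow from Poincaré's inequality and (3.9).

Write $\partial_1=\partial_x^\xi$. The pressure solves $\nabla\cdot(\mathsf A\nabla P)=Jf$, where
$$
\mathsf A=\begin{pmatrix}J&-\xi_x\\-\xi_x&(1+\xi_x^2)/J\end{pmatrix},\qquad f=-2(\partial_1u_1)^2-2\partial_1u_2\,(\partial_1u_2+V'+q).
$$
We have $P=\eta$ at the top, and the flux $Q=(\mathsf A\nabla P)_2$ vanishes at the bottom. Since $\delta^{-1/2}a=o(1)$, (3.9) gives $\|f\|_5\lesssim aN$. Apply the variational estimate for $\Delta$ to the $x$-derivatives of $P$, absorbing the term $(\mathsf A-I)\nabla P$. This bounds $\nabla P$ in $L_z^2H^5_x$. The equation then bounds $Q_z$ in $L^2_zH^4_x$, and hence the trace of $Q$ in $H^{9/2}$. At the top,
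$$
Q=(1+\eta_x^2)(1-\mathfrak a)-\eta_x^2 .
$$
This bounds $\mathfrak a-1$. Then (3.8) bounds $(\eta_t,K_t)$, and (3.5) and (3.10) bound $W$.

The Euler equation and (3.7) now bound $v_t$ and $q_t$ by $\mathcal O(aN)$ in $L_z^2H_x^5$; here we use $|W|_5=o(\delta)$. Differentiating (3.6) in $t$ bounds $\nabla v_t$ in $L_z^2H_x^4$. Thus $(Jf)_t=\mathcal O(aN)$ in $L_z^2H_x^2$. Repeating the elliptic argument for $P_t$ bounds the trace of $Q_t$ in $H^{3/2}$, and therefore $\mathfrak a_t$ in $L^\infty$. $\square$

### 3.3. The vertical velocity

Define $\psi$, $w$ and $W^\flat$ from the nonzero Fourier modes of $(\eta,K,q)$, by the linear formulas of Subsection 2.2. The next lemma shows that $W^\flat$ approximates $W$ with no loss of derivatives.

**Lemma 3.3.** *We have $\|W^\flat\|_6+\|W^\flat_z\|_5\lesssim aN$ and*
$$
\|JW-W^\flat\|_6+\|W-W^\flat\|_6+[\eta_t+\psi_x|_{z=0},\,K_t+\eta_x]_5=\mathcal O(a^2N^2).
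$$

*Proof.* The equation for $\psi^q$ gives $\|\nabla^2\psi^q\|_6\lesssim\|q\|_6$. The first claim follows from this, the trace theorem, (3.10), and the rapid decay of $d_m^-$ in $m$.

Let $\tilde v=(v_1-V'\xi,v_2)$. By (3.6), its flat divergence and curl equal $0$ and $q-V''\xi$, up to errors $\mathcal O(a^2N^2)$ in $\|\cdot\|_5$. The field $e=\tilde v-\langle\tilde v\rangle-\nabla^\perp\psi$ satisfies $e_1=0$ at the top and $e_2=0$ at the bottom. Therefore $\|\nabla e\|^2=\|\nabla\cdot e\|^2+\|\operatorname{curl}e\|^2$, and the same holds for its $x$-derivatives. The $z$-derivatives of $e$, and also $\langle v_2\rangle$, are recovered from the divergence and curl. We conclude that
$$
\|e\|_6+\|\nabla e\|_5+\|r\|_6+\big\|r|_{z=0}\big\|_{H^{11/2}}=\mathcal O(a^2N^2),\qquad r:=v_2+\psi_x . \tag{3.12}
$$
By (3.8), $\eta_t+\psi_x|_{z=0}=r|_{z=0}-K\eta_x$. Also $r_K:=K_t+\eta_x=(1-\mathfrak a)\eta_x-KK_x$ is $\mathcal O(a^2N^2)$ in $H^{9/2}$. This proves the bound on the surface terms.

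By (2.6) and (3.5),
$$
JW-W^\flat=r-\Xi(r|_{z=0}-K\eta_x,\,r_K)-v_1\xi_x .
$$
By (3.9), (3.10) and (3.12), this equals $\Pi(K\eta_x)-v_1\Pi\eta_x$ up to an acceptable error. Apply $Z^j$ with $|j|\le6$. Terms in which a derivative falls on $v_1$ are acceptable by (3.9). So is $(v_1-K)Z^j\Pi\eta_x$, because
$$
|v_1-K|\lesssim|z|^{1/2}\|v_z\|_1,\qquad\big\||z|^{1/2}Z^j\Pi\eta_x\big\|\lesssim\|\eta\|_{H^6}.
$$
It remains to bound $Z^j\Pi(K\eta_x)-KZ^j\Pi\eta_x$. Let $p_m(z)$, $m\in\mathbb Z$, be the symbol of $Z^j\Pi$. The $m$-th complex Fourier coefficient of this commutator is
$$
\sum_l(p_m-p_l)\,\hat K(m-l)\,il\,\hat\eta(l).
$$
We have $\|p_m-p_l\|_{L^2_z}\lesssim|m-l||l|^{9/2}$ if $|m-l|\le|l|/2$, and $\|p_m-p_l\|_{L^2_z}\lesssim|m-l|^{11/2}$ otherwise. Young's inequality bounds the commutator by $C\|K\|_{\dot H^{11/2}}\|\eta\|_{H^6}$, as required.

Finally, $W-JW=-(\xi_z/J)\,JW$. The only term not covered by the product estimates is the one in which six derivatives fall on a single factor $\xi_z$. For it we use $|JW|\lesssim|z|^{1/2}\|\partial_z(JW)\|_1$ and the weighted bound in (3.10). $\square$

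### 3.4. Energy estimates

Fix $\Lambda\ge1$, and define
$$
\Phi^2=\frac{\nu^2}{\gamma^4}\sum_mm^{12}\big(\|W_m^\flat\|_*^2+\|VW_m^\flat\|_*^2\big),\qquad\mathcal D=\frac1{\nu^2\gamma^4}\sum_m\min(m,\Lambda)\,m^{12}\|q_m\|_\sharp^2 .
$$

**Proposition 3.4.** *With $C$ independent of $\Lambda$, and with both constants independent of $M$,*
$$
N(T)^2+\int_0^T\mathcal D\le C\Big(N(0)^2+\frac{\nu^2}{a^2}[\eta,K]^2_{11/2}(T)+\int_0^T\Phi^2\Big)+C_\Lambda\int_0^T(1+\Phi)N^2. \tag{3.13}
$$

*Proof.* • *The vorticity.* Equation (3.7) reads
$$
\zeta_T+(Y+G)\zeta_\theta+F\zeta_Y=-\varrho F,\qquad G=\frac{v_1}\gamma,\quad F=\frac{V'W}{\gamma^2},\quad\varrho=\frac{V''}{\kappa\nu^2V'} . \tag{3.14}
$$
The function $\varrho$ is bounded and its $Y$-derivatives are $O(\delta)$. Let $F^\flat=V'W^\flat/\gamma^2$. In the variables $(\theta,Y)$, Lemmas 3.2 and 3.3 give
$$
\begin{gathered}
\|\nabla G\|_{H^5}+\|F^\flat_Y\|_{H^5}+\delta\|F^\flat\|_{H^6}\lesssim\nu^{1/2}N,\\
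\|G\|_{L^\infty}+\|F-F^\flat\|_{H^6}=o(1)N,\qquad\sup_Y\|F^\flat\|_{H^6_\theta}\lesssim\Phi .
\end{gathered}\tag{3.15}
$$
Thus, for $j_1+j_2\le6$, the function $h=\partial_\theta^{j_1}\partial_Y^{j_2}\zeta$ satisfies
$$
h_T+Yh_\theta+(Gh)_\theta+(Fh)_Y=-f+\tilde f,\qquad\|\tilde f\|\lesssim(1+\Phi)N .
$$
Here $f=\varrho\,\partial_\theta^{j_1}F^\flat$ if $j_2=0$, and $f=0$ otherwise. Since $F$ vanishes on the boundary, the equation holds on $\mathbb T\times\mathbb R$ after extension by zero.

Let $(m,\tau)$ be dual to $(\theta,Y)$, and let $\mu=\delta|m|$. Define the Fourier multiplier $\mathsf M$ to be zero for $m=0$, and otherwise
$$
\mathsf M=\operatorname{sgn}(m)\min\Big(1,\frac\Lambda{|m|}\Big)\Big(\arctan\frac\tau\mu-\arctan\frac\tau{\mu+1}\Big).
$$
It satisfies $|\mathsf M|\le\frac\pi2$, $|\tau\mathsf M|\le1$, $|m\mathsf M|\le2\Lambda$, and
$$
m\,\partial_\tau\mathsf M\ge\min(|m|,\Lambda)\frac\mu{\mu^2+\tau^2}-\Lambda .
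$$
Let $D(h)$ be the quadratic form whose symbol is the first term on the right. Let $\mathcal Q(h)=\|h\|^2+\frac12(\mathsf Mh,h)\approx\|h\|^2$.

The operator $Y\partial_\theta$ acts on the Fourier side as $-m\partial_\tau$. Its contribution to $d\mathcal Q/dT$ is therefore at most $-\frac12D(h)+\Lambda\|h\|^2$. The terms containing $G$ and $F$ contribute at most $C_\Lambda(1+\Phi)\|h\|^2$, because $\mathsf M\partial_\theta$ and $\mathsf M\partial_Y$ are bounded. The source $f$ has zero mean in $\theta$ and vanishes on the boundary, so
$$
\sum_{m\neq0}\int\Big(\mu+\frac{\tau^2}\mu\Big)|\hat f|^2d\tau\approx\sum_{m\ge1}\|f_m\|_*^2\lesssim\Phi^2 .
$$
Its contribution is thus at most $C\Phi D(h)^{1/2}$. By duality, extending test functions to the line, we also have $\mathcal D\lesssim D(\partial_\theta^6\zeta)$. Summing over $h$, we obtain, for some $c_0>0$,
$$
\frac d{dT}\sum\mathcal Q(h)+c_0\mathcal D\le C\Phi^2+C_\Lambda(1+\Phi)N^2 . \tag{3.16}
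$$

• *The surface.* Write $\partial=\partial_x^6$, and let $\dot f=\partial f-(\partial\xi)\,\partial_z^\xi f$ be the good unknown. Leibniz's rule gives
$$
\partial(\partial_i^\xi f)=\partial_i^\xi\dot f+(\partial\xi)\,\partial_z^\xi\partial_i^\xi f+\mathcal C_i(f).
$$
Here $\mathcal C_i(f)$ collects the terms of $\partial\big((\partial_i\xi/J)f_z\big)$ in which at least two factors are differentiated. By Lemma 3.2, (3.9) and (3.10), $\mathcal C_i(u)$ and $\mathcal C_i(P)$ are $\mathcal O(a^2N^2)$ in $L^2$.

Let $\simeq$ denote equality up to such errors, in the strip or on its boundary. Applying $\partial$ to (1.1), we get
$$
\begin{gathered}
(\partial_t^\xi+u\cdot\nabla^\xi)\dot u+\dot u\cdot\nabla^\xi u+\nabla^\xi\dot P\simeq0,\\
\nabla^\xi\cdot\dot u\simeq0,\qquad J\operatorname{curl}^\xi\dot u\simeq\partial q-(V''+q_z)\partial\xi .
\end{gathered}
$$
At the bottom, $\dot u_2=0$. At the top, $\dot P=\mathfrak a\,\partial\eta$ and $\dot u_2-\eta_x\dot u_1\simeq\partial\eta_t+(K\partial\eta)_x$. Let
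$$
\mathcal E=\frac12\iint|\dot u|^2J\,dx\,dz+\frac12\int\mathfrak a|\partial\eta|^2dx .
$$
Write $\doteq$ for equality up to $O(\gamma a^2(1+\Phi)N^2)$. This includes all errors $\mathcal O(a^3N^3)$.

Apart from the term $V'+q$ in $\partial_yu_1$, the entries of $\nabla^\xi u$ are $\mathcal O(aN)$ in $L^\infty$. Also $\|q\|_{L^\infty}\lesssim\nu^2\gamma N\lesssim\gamma$. Integration by parts and the bounds on $\mathfrak a$ therefore give
$$
\mathcal E_t\doteq-\iint V'\dot u_1\dot u_2 .
$$
This Reynolds stress has to be integrated by parts in time. We start from the identity
$$
\partial_z^\xi(\dot u_1\dot u_2)+\tfrac12\partial_x^\xi(\dot u_1^2-\dot u_2^2)=\dot u_2\operatorname{curl}^\xi\dot u+\dot u_1\nabla^\xi\cdot\dot u .
$$
Multiply it by $V(z)J$ and integrate. There is no boundary term, since $V(0)=0$ and $\dot u_2=0$ at the bottom. As $\dot u_2\simeq\partial v_2$ and $\|q_z\|_{L^\infty}=\mathcal O(N)$, we obtain
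$$
\mathcal E_t\doteq\iint V\partial v_2\,(\partial q-V''\partial\xi)-\iint V\partial v_2\,\partial\xi\,q_z .
$$
In the last integral, integrate by parts in $z$, and then move one $x$-derivative off $\partial\partial_zv_2$. Since $|V|\lesssim|z|$, (3.10) bounds $V\nabla\partial\xi$ in $L_z^\infty L^2_x$. With $q\in L_z^2H_x^2$ and (3.11), this integral is $\mathcal O(a^3N^3)$.

Let $D_0=\partial_t+V\partial_x$. By (3.5), (3.10) and Lemma 3.3, $V\partial v_2\simeq V\partial W+VD_0\partial\xi$. By (3.7), $D_0q=-V''W-v_1q_x-Wq_z$. Define
$$
\tilde{\mathcal E}=\mathcal E-\iint V\partial\xi\,\partial q+\frac12\iint VV''|\partial\xi|^2 .
$$
When we differentiate $\tilde{\mathcal E}$, the two terms $\iint VV''\partial\xi\,\partial W$ cancel. What remains is
$$
\tilde{\mathcal E}_t\doteq\iint V\partial W^\flat\,\partial q-\iint V\partial_x^7\xi\ \partial_x^5(v_1q_x+Wq_z).
$$
The first integral is $O(\gamma^4\Phi\mathcal D^{1/2})$. The second is negligible: $\|V\partial_x^7\xi\|\lesssim aN$, and $v_1q_x+Wq_z=\gamma(Gq_\theta+Fq_Y)$ is controlled by (3.15). Hence
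$$
a^{-2}\,\frac{d\tilde{\mathcal E}}{dT}\lesssim\Phi\mathcal D^{1/2}+(1+\Phi)N^2 . \tag{3.17}
$$

Let $\mathcal H=\sum\mathcal Q(h)+a^{-2}\tilde{\mathcal E}$. By (3.10), (3.11) and the trace bound $\|K\|_{\dot H^{11/2}}\lesssim\|\nabla v\|_5$,
$$
|\mathcal H|\lesssim N^2,\qquad N^2\le C\mathcal H+C'\nu^2a^{-2}[\eta,K]_{11/2}^2 .
$$
Adding (3.16) and (3.17) and integrating proves (3.13). $\square$

### 3.5. The short wave limit

In this subsection we work in regime (II) with $\Lambda=1$. Let $A_k=ia^{-1}e^{ic_1^-t}\alpha_1^-$. By (1.5), (2.7) and (2.8),
$$
\Phi\lesssim|A_k|+o(1)N+\nu\mathcal D^{1/2}.
$$
Here we used that $|V|\lesssim1$ on the supports of the defects, and that $|V|\lesssim\nu^{-1}$ everywhere. So (3.13) becomes
$$
N(T)^2+\int_0^T\mathcal D\lesssim N(0)^2+\int_0^T\big((1+|A_k|)N^2+|A_k|^2\big). \tag{3.18}
$$

**Lemma 3.5.** *Suppose $N\le M$ on $[0,T_k]$, where $T_k\to T_*<\infty$. Extend $A_k$ and $\zeta$ to be constant in $T$ beyond $T_k$. Along a subsequence, $A_k$ converges uniformly and $\zeta$ converges locally uniformly, and the limit solves (1.6) on $[0,T_*]$. For each fixed $(m,\pm)\ne(1,-)$, we have $e^{imc_m^\pm t}\alpha_m^\pm(t)-\alpha_m^\pm(0)=o(a)$, uniformly for $\gamma t\le T_k$.*

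*Proof.* By (3.18), $\int\mathcal D\,dT$ is bounded. We write $o_2(1)$ for a quantity that tends to zero in $L^2(0,T_k)$.

Identity (2.9) holds for the nonlinear solution with an error $\mathcal O(a^2)$. This follows from Lemmas 3.2 and 3.3, after integrating by parts in the term $\int\xi^\pm(Wq_z)_m\,dz$. Also $|\beta^\pm-\alpha^\pm|\lesssim\|q\|=o(a)$. If $(m,\pm)\ne(1,-)$, then (2.8) shows that the right side of (2.9) is $\gamma a\,o_2(1)$. This proves the last claim.

For the remaining wave, let
$$
B=ia^{-1}e^{ic_1^-t}\beta_1^-=A_k+o(1),\qquad n_k=-2n_1^-\to1,\qquad\chi(Y)=-\frac{\nu\,d_1^-(z)}{\lambda V'(z)} .
$$
By Lemma 2.1, $\chi$ tends to $\vartheta(s)e^s$ in $C^1$, as a function of $s=\delta Y$. Inserting (1.5) into (2.9) gives
$$
\frac{\pi\sigma}{n_k}B'=-\int\chi\zeta_1\,dY-iI_1A_k+o(1),\qquad I_1=\int(1-\vartheta)\vartheta e^{2s}\,\frac{ds}s . \tag{3.19}
$$

The part of $F^\flat$ that comes from $\alpha_1^-d_1^-$ is $(V'/\nu)^2\chi\operatorname{Re}(A_ke^{i\theta})$. The rest of $F$ is $o_2(1)$ in $L^\infty$. More precisely, the rest of $F_1^\flat$ is $O(\nu^2\mathcal D^{1/2})$ in $L^\infty$, by (2.7). Since $\int|\chi o_R|\,dY\lesssim|\log\delta|\lesssim\nu^{-1}$ and $\|F-F^\flat\|=o(1)$, for each fixed $R$ we obtain
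$$
\int\chi o_R\,\varrho F_1\,dY=I_2A_k+o_2(1),\qquad I_2=\mathrm{P.V.}\!\int\vartheta^2e^{2s}\,\frac{ds}s .
$$
The choice of $\vartheta$ gives $I_1+I_2=0$. Let
$$
X_k=-i\int\chi o_R\zeta_1\,dY-\frac{\pi\sigma}{n_k}B .
$$
Test (3.14) with $\chi o_R$, and use $Yo_R=1-Re_R$ and (3.19). We find
$$
X_k'=R\int\chi e_R\zeta_1\,dY+i\int\chi o_R(F\zeta_Y)_1\,dY+o_2(1). \tag{3.20}
$$
Thus $X_k$ is bounded in $H^1(0,T_k)$ for each $R$, while $|X_k+\pi\sigma A_k|\lesssim MR^{-1/2}+o(1)$. By a diagonal argument, a subsequence of $A_k$ converges uniformly to some $A$.

By (3.14), $\zeta_T$ is bounded in $L^2_TL^2_{\rm loc}$. Since $\zeta$ is bounded in $H^6$, a further subsequence converges locally uniformly, and $\zeta$ and $\zeta_Y$ converge weakly in $L^2$. Moreover $\varrho\to1$ and $F\to\operatorname{Re}(Ae^{i\theta})$ locally, and $\chi o_RF\to o_R\operatorname{Re}(Ae^{i\theta})$ strongly in $L^2_{T,\theta,Y}$. Therefore (3.14) tends to the transport equation in (1.6), and (3.20) tends to the second identity in (2.10). $\square$

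### 3.6. Proofs of the nonlinear theorems

We use the standard local theory in the following form. Smooth data with positive depth and $\mathfrak a>0$ generate a unique smooth solution. It continues as long as the curvature of the surface and $\|u\|_{W^{1,\infty}}$ stay bounded, and the depth and $\mathfrak a$ stay bounded away from zero. These are the two main theorems of [23]. They are stated there for $x\in\mathbb R^d$, and we use their periodic version, which has the same proof. By Lemma 3.2, the solution continues as long as $N\le M$.

We next check that, in both regimes, (1.7) implies
$$
N(0)\lesssim M_0 . \tag{3.21}
$$
If $|\xi|_6=o(\delta)$, the map $(x,z)\mapsto(x,z+\xi)$ is close to the identity in the variables $(x,z/\delta)$. By the chain rule and (3.9), composition with it is bounded for $\|\cdot\|_s$, $s\le6$. If also $|\nabla\xi|_5\le1$, it is bounded for $\|\nabla\cdot\|_5$.

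Apply this first with $\xi=\Xi(\eta_0,0)$. The trace theorem gives $[\eta_0,K_0]_6\lesssim M_0a$. Then apply it with $\xi=\Xi(\eta_0,K_0)$, and note that
$$
\|V(z+\xi)-V(z)\|_6\lesssim\nu M_0a,\qquad\|V'(z+\xi)-V'(z)\|_6\lesssim\nu^3M_0a .
$$
This proves (3.21).

• *Proof of Theorem 1.2.* We use regime (I), with any $\gamma\in[\varepsilon^{2/3}L^{30},\gamma_0]$ and a small fixed $\gamma_0$. By (3.21), $N(0)\lesssim\varepsilon/a\lesssim L^{-45}$. On an interval $[0,T]\subset[0,1]$ where $N\le1$, let
$$
S=\sup N+\|\Phi\|_{L^2(0,T)} .
$$
The nonzero modes of $(\eta,K,q)$ solve (2.5) with a forcing term. Its components are
$$
\eta_t+\psi_x|_{z=0},\qquad K_t+\eta_x,\qquad-v_1q_x-Wq_z-V''(W-W^\flat).
$$
By Lemma 3.3 and (3.15), the norm of the forcing in $\mathcal X$ is $O(\gamma a(\Phi+N)N)$. Its norm in $L^1_t\mathcal X$ is therefore $O(aS^2)$.

Let $(\eta^\ell,K^\ell,q^\ell)$ be the solution of (2.5) with the same data. It does not depend on $\gamma$. Its data are $O(\varepsilon)$ in $H^6\times H^{11/2}\times H^1$, which embeds compactly in $\mathcal X$. Theorem 1.1 and Duhamel's formula give, on nonzero modes,
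$$
\|(\eta,K,q)-(\eta^\ell,K^\ell,q^\ell)\|_{\mathcal X}\lesssim aS^2 . \tag{3.22}
$$

For $m\le L^3$, we estimate the terms of $\Phi$ and of $[\eta,K]_{11/2}$ by (3.3), Theorem 1.1 and Duhamel's formula. For $m>L^3\ge\Lambda$, we use (2.7) and (2.8); the defects there are smaller than any power of $\varepsilon/m$. This gives
$$
\int_0^T\Phi^2\lesssim L^{42}\Big(\frac\varepsilon a+S^2\Big)^2+\int_0^T\Big(\frac{\mathcal D}\Lambda+N^2\Big),\qquad\frac{[\eta,K]_{11/2}}a\lesssim L^{21}\Big(\frac\varepsilon a+S^2\Big)+L^{-3/2}N .
$$
Insert these bounds into (3.13), and use $C_\Lambda\Phi N^2\le\Phi^2+C_\Lambda^2N^2$. Fix $\Lambda$ large enough to absorb the term $\mathcal D/\Lambda$. Gronwall's inequality yields
$$
S\lesssim L^{21}(\varepsilon/a+S^2).
$$
Since $L^{42}\varepsilon/a\lesssim L^{-3}$, a continuity argument gives $S\lesssim L^{21}\varepsilon/a$ up to $T=1$. This proves the existence statement and the bound on $\|\eta\|_{H^6}$.

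The right side of (3.22) is now $O(\varepsilon^2\gamma^{-3/2}L^{42})$. Take $\bar V=V+\langle v_1\rangle$. By (3.12), the velocity satisfies the same bound, since returning from $z$ to $y$ costs only $O(a^2N^2)$ in $L^2$. For a given $t$, the choice $\gamma=\min(\gamma_0,1/t)$ gives (1.4). $\square$

• *Proof of Theorem 1.3.* As long as $N\le M$, we have $\xi=o(\delta)$, so $\tilde\zeta_k-\zeta\to0$ locally uniformly. Also $a^{-1}\alpha_m^\pm(0)\to\alpha_m^{\pm,0}$, by (2.2). Hence every limit in Lemma 3.5 has the data $(A^0,\zeta^0)$.

Let $A_*$ be the right side of (1.8) at $T=T_0$. By (3.18) and (3.21), the bound $|A_k|\le A_*+1$ implies $N\le M_1$ for $T\le T_0$, with $M_1$ independent of $M$. Choose $M=M_1+1$, and let $T_k\le T_0$ be the maximal time up to which $N\le M$.

By Lemma 3.5 and Proposition 2.2,
$$
\limsup_{k\to\infty}\ \sup_{[0,T_k]}|A_k|\le A_* .
$$
Thus $N\le M_1<M$ on $[0,T_k]$ for large $k$, and so $T_k=T_0$. Lemma 3.5 now produces a solution of (1.6) on $[0,T_0]$. By uniqueness, the whole family converges. Since $T_0$ is arbitrary, Proposition 2.2 gives statement 1.

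Lemma 3.5 also gives the expansion of each Fourier coefficient of $\eta/a$. The bound in $H^6$ makes the tail uniformly small in $H^5$, which proves statement 2. $\square$

• *Proof of Corollary 1.4.* Let $2\pi/k_0$ be the fixed period. Take the data (1.10) with $k=jk_0$ and $j\to\infty$. Apply Theorem 1.1 for the period $2\pi/k_0$ to the mode $m=j$, and change units. The amplitude $A_k^\ell$ of the linear solution then satisfies
$$
\int_0^\infty|A_k^\ell|^2dT\le C_1(A^0)^2,
$$
with $C_1$ independent of $A^0$ and of large $k$. By (3.4), the amplitude of the corresponding free wave remains $o(a)$.

Let $T_0=16C_1$. Then $|A_k^\ell|\le A^0/4$ at some $T\le T_0$. Fix $A^0$ so large that (1.9) gives $|A|\ge A^0/2$ on $[0,T_0]$. By Theorem 1.3, $\|\eta-\eta^\ell\|_{L^2}\gtrsim a$ at that time.

In the units of the fixed period, $\varepsilon$ and $a\approx\gamma^{3/2}$ differ only by powers of $k\approx L^2$. The same is true of the two units of time. The corollary follows. $\square$
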